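\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\hardy}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\begin{document}

\title[Equilibria of bounded semialgebraic systems]{Equilibria of bounded
semialgebraic dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a polynomial vector field on $\R^n$ with bounded forward
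trajectories has an equilibrium, and that the indices of its equilibria, when
finite in number, sum to $(-1)^n$. This removes the genericity hypothesis from a
1990 theorem of Cima and Llibre. Both conclusions fail for smooth vector fields.
More generally, we consider semialgebraic differential inclusions, such as
piecewise polynomial Filippov systems, on noncompact semialgebraic manifolds. If
the equilibria form a compact set, then either a non-oscillating trajectory
escapes to infinity or the system is homotopic near infinity to an
inward-pointing one. The same argument shows that every semialgebraic Filippov
system has, from every initial state, a solution that does not begin by
chattering. The proofs combine resolution of singularities of polynomials with
the model theory of Hardy fields.
\end{abstract}

\maketitle

\section{Introduction}

We seek to deduce the existence of an equilibrium from the fact that no
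trajectory runs off to infinity. In the plane, the Poincar\'e--Bendixson theorem
permits this deduction. In higher dimensions it is false for smooth systems. We
show that it is valid in every dimension for systems described by finitely many
polynomial equations and inequalities, even discontinuous ones.

\subsection{Motivation}
Call a vector field on $\R^n$ \emph{bounded} if each forward trajectory is
bounded. Jones and Yorke \cite{JY} constructed a bounded flow on $\R^3$ without
equilibria, and Kuperberg and Reed \cite{KR} gave one whose trajectories have
uniformly bounded diameters. The classical positive results therefore assume
more than boundedness. They compute the sum of the indices of the equilibria
from a compact attractor \cite{CMV,Hof} or an isolating neighborhood \cite{McC}.
A bounded system need not have either.

Cima and Llibre \cite{CL} proved that the indices of a \emph{generic} bounded
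polynomial vector field with isolated equilibria sum to $(-1)^n$. To our
knowledge, it has remained open for $n\ge3$ whether genericity can be dropped,
and even whether an equilibrium must exist. The closest result without a
nondegeneracy hypothesis is due to Brunella \cite{Bru}: an isolated zero of an
analytic vector field in dimension three is the limit of a nonconstant
trajectory in one of the two time directions. An inversion of $\R^3$ turns this
into a statement about polynomial vector fields near infinity. The obstacle to a
direct analysis in general is that resolution of singularities of vector fields
is available only up to dimension three \cite{Pan}. Much more is known for
gradient fields \cite{DJK,KMP}, by methods that use the potential.

The question has a counterpart for populations and chemical reactions.
Permanence, which provides a compact attractor in the positive orthant, implies
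the existence of a positive equilibrium. For Lotka--Volterra systems mere
persistence suffices, by an averaging argument special to those equations
\cite{HS}. One would like the same conclusion for arbitrary polynomial or
rational rates.

A second question comes from hybrid systems. A discontinuous differential
equation has Filippov solutions from every state \cite{Fil}, but these can switch
modes infinitely often in every initial time interval. Such a solution is not an
execution of the associated hybrid automaton, since it has no first mode.
Solutions with a first mode have been constructed for special classes, such as
certain linear relay systems \cite{LSC,PHN}. Replacing time by its reciprocal
makes their existence another question about escape to infinity.

\subsection{Contributions}
Our main result (Theorem~\ref{thm:main}) concerns a semialgebraic differential
inclusion on a semialgebraic $n$-manifold $M$, with a compact set of equilibria.
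Unless some trajectory tends to infinity without oscillating, the inclusion is
homotopic near infinity to an inward-pointing field, and its total index is
$(-1)^n\chi(M)$. We make no assumption on dimension, degree, nondegeneracy or
uniqueness of solutions. The case $M=\R^n$ gives the formula of Cima and Llibre
without genericity (Corollary~\ref{cor:cl}), and the case of the positive orthant
shows that persistence implies a positive equilibrium
(Corollary~\ref{cor:persist}). We also prove that every semialgebraic inclusion
has solutions with a first mode (Theorem~\ref{thm:peano}).

We never resolve the singularities of the vector field. Instead, we resolve an
arbitrary finite family of test polynomials, and use the resolution to construct
outward directions along which each test polynomial $p$ satisfies
$\dot p/p=\log|p|+O(1)$. If the vector field is not homotopic to an inward one,
it must point in such a direction at arbitrarily distant points. These points
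assemble into a solution in an abstract ordered differential field.

The passage from this abstract solution to a real trajectory rests on a deep
theorem of Aschenbrenner, van den Dries and van der Hoeven \cite{ADH}, which we
use as a black box. The relation between non-oscillating trajectories and
valuations is well established; see, for example, \cite{CMR}. What we supply is a
topological criterion for the existence of the valuation.

\subsection{Reader's Guide}
Section~\ref{sec:dyn} fixes terminology and states what we need about Hardy
fields. The central argument is Proposition~\ref{prop:alt} in
Section~\ref{sec:fields}, which treats continuous vector fields.
Section~\ref{sec:incl} approximates inclusions by such fields; a reader interested
only in polynomial vector fields may skip it. Sections~\ref{sec:equil}
and~\ref{sec:exec} contain the two main theorems and do not depend on each other.

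\section{Semialgebraic dynamics}\label{sec:dyn}

In this section, we define the systems under study, their index, and the
escaping trajectories we will construct.

We use the following standard facts of semialgebraic geometry \cite{BCR}: the
Tarski--Seidenberg principle, cell decomposition and choice, the semialgebraic
Sard and Tietze theorems, and the finiteness theorem, by which a closed
semialgebraic set is a finite union of sets defined by non-strict polynomial
inequalities. A positive semialgebraic function of one variable $R$ lies between
$R^{-j}$ and $R^j$ for some $j$ and all large $R$. Finally, a semialgebraic
condition makes sense in any ordered field containing $\R$, through any of its
quantifier-free descriptions.

\subsection{Inclusions}
Throughout, $A\subset\R^N$ is a closed semialgebraic set, and $\rho$ is a
polynomial such that every set $A\cap\{\rho\le R\}$ is compact. One can always
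take $\rho(x)=|x|^2$. We write $A_R=A\cap\{\rho=R\}$, and $B(x,r)$ denotes an open
ball.

\begin{defn}
A set-valued map into a Euclidean space is \textbf{regular} if it is locally
bounded and has closed graph and nonempty values. An \textbf{inclusion} on $A$ is
a regular map $F\colon A\rightrightarrows\R^N$ with semialgebraic graph and convex
values. A single-valued inclusion, that is, a continuous semialgebraic map
$X\colon A\to\R^N$, is called a \textbf{vector field}.

An \textbf{equilibrium} of $F$ is a point $x$ with $0\in F(x)$. A
\textbf{trajectory} is a locally absolutely continuous curve $x\colon[0,T)\to A$,
where $0<T\le\infty$, such that $\dot x\in F(x)$ almost everywhere.
\end{defn}

By Carath\'eodory's theorem, the pointwise convex hull of a regular map is
regular.

\begin{example}[Filippov systems]
Partition $\R^n$ into finitely many semialgebraic cells, and assign a polynomial
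vector field $X_i$ to each open cell $U_i$. The Filippov regularization
$F(x)=\conv\{X_i(x)\mid x\in\overline{U_i}\}$ is an inclusion. \qed
\end{example}

\subsection{The index}
The following lemma lets us represent an inclusion, away from its equilibria, by
a continuous map.

\begin{lemma}\label{lem:acute}
Let $G\colon Z\rightrightarrows\R^N$ be a regular map on a subset $Z$ of $\R^N$,
with convex values not containing $0$. Then there is a continuous map
$\zeta\colon Z\to\R^N$ with $\ip{\zeta(x)}{v}>0$ for all $x\in Z$ and $v\in G(x)$.
\end{lemma}
\begin{proof}
The point of $G(x_0)$ nearest to $0$ has positive inner product with every
element of $G(x_0)$. By regularity, the same holds with $G(x)$ in place of
$G(x_0)$ for $x$ near $x_0$. Combine these constant vectors using a partition of
unity.
\end{proof}

We say that such a $\zeta$ is \textbf{acute} to $G$. The maps acute to $G$ form a
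convex set and vanish nowhere.

By a \textbf{semialgebraic manifold} we mean a smooth submanifold $M\subset\R^N$
without boundary that is a closed semialgebraic subset. Inclusions and vector
fields on $M$ are required to be tangent to $M$, and we take $\rho(x)=|x|^2$. For
large $R$, the set $M\cap\{\rho\le R\}$ is a compact manifold with boundary $M_R$,
and it is a deformation retract of $M$. We write $\nu$ for its outward unit
normal along $M_R$.

\begin{defn}
Let $F$ be an inclusion on $M$ whose equilibria form a compact set. For large
$R$, choose a section $\zeta$ of $TM$ over $M_R$ that is acute to $F$. The
\textbf{total index} $\ind F$ is the sum of the Poincar\'e--Hopf indices of any
continuous extension of $\zeta$ to $M\cap\{\rho\le R\}$ with finitely many zeros.
\end{defn}

Lemma~\ref{lem:acute} and orthogonal projection give an acute section on the
whole complement of the equilibria, so $\ind F$ does not depend on the choices. It
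is zero if there are no equilibria. For a vector field with finitely many zeros,
it is the sum of their indices.

\subsection{Hardy fields}
A \textbf{Hardy field} is a field of germs at $+\infty$ of differentiable real
functions that is closed under differentiation. Each of its elements eventually
has constant sign, is eventually monotone, and has a limit in $[-\infty,\infty]$.
We write $t$ for the germ of the identity. The following notion from
\cite[Sec.~10.5]{ADH} abstracts L'H\^opital's rule.

\begin{defn}
Let $K$ be an ordered field with a derivation $f\mapsto f'$ and a convex subring
$\OO\ni1$. Write $f\prec g$ if $g\ne0$ and $f/g$ belongs to the maximal ideal of
the valuation ring $\OO$. We call $K$ a \textbf{pre-$H$-field} if
\begin{enumerate}
\item[(H1)] $f'\prec g'/g$ whenever $f\in\OO$ and $0\ne g\prec1$; and
\item[(H2)] $g'>0$ whenever $g>\OO$.
\end{enumerate}
\end{defn}

Every Hardy field containing $\R$ is a pre-$H$-field, with $\OO$ the ring of
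bounded germs. In particular, so is $\R(t)$. Extensions of pre-$H$-fields are
understood to respect the order, the derivation and the valuation ring. We will
not need the definition of an \emph{$H$-closed field} (a Liouville closed,
$\omega$-free, newtonian $H$-field), only the following facts.

\begin{thm}[Aschenbrenner, van den Dries and van der Hoeven]\label{thm:adh}
\leavevmode
\begin{enumerate}[(i)]
\item Every pre-$H$-field has an $H$-closed extension.
\item Any two $H$-closed extensions of $\R(t)$ satisfy the same first-order
sentences in the language of ordered differential fields with parameters from
$\R(t)$.
\item Some Hardy field $\hardy$ containing $\R(t)$ is $H$-closed, and in particular
real closed.
\end{enumerate}
\end{thm}

For (i), see \cite[Secs.~10.5 and 16.2]{ADH}. Part (ii) follows from quantifier
elimination \cite[Thm.~16.0.1]{ADH}, since the grounded $H$-field $\R(t)$ has only
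one $\Lambda\Omega$-cut \cite[Sec.~16.3]{ADH}. For (iii), see \cite{vdH} and
\cite[Sec.~16.6]{ADH}; in fact, every maximal Hardy field is $H$-closed
\cite{ADH2}. We fix $\hardy$ for the rest of the paper.

\subsection{Escape curves}

\begin{defn}
Let $G\colon A\rightrightarrows\R^N$ have semialgebraic graph. An \textbf{escape
curve} for $G$ is an element $y\in\hardy^N$ satisfying the semialgebraic condition
\begin{equation}\label{eq:escape}
y\in A,\qquad \rho(y)=t,\qquad
y'=\mu v\ \text{ for some $\mu>0$ and $v\in G(y)$}.
\end{equation}
\end{defn}

Since $\hardy$ is real closed, we may take $\mu$ and $v$ to be germs in $\hardy$,
and then \eqref{eq:escape} holds pointwise for large $t$. The time change
$d\tau=\mu\,dt$ turns $y$ into a $C^1$ solution of $\dot x\in G(x)$ that tends to
infinity, in finite or infinite forward time. This solution is
\textbf{non-oscillating}: for every semialgebraic set $S$, it eventually stays in
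$S$ or eventually stays outside $S$.

\begin{cor}\label{cor:transfer}
If \eqref{eq:escape} has a solution $y\in K^N$ for some pre-$H$-field $K$
extending $\R(t)$, then $G$ has an escape curve.
\end{cor}
\begin{proof}
The solvability of \eqref{eq:escape} is an existential sentence with parameters
from $\R(t)$. It holds in an $H$-closed extension of $K$, and hence in $\hardy$, by
Theorem~\ref{thm:adh}.
\end{proof}

\begin{example}
Escape curves cannot be required to be semialgebraic. The planar system
$\dot x_1=1+x_1^2$, $\dot x_2=x_1$ has no equilibria, and its trajectories are the
curves $x_2=\frac12\log(1+x_1^2)+c$. \qed
\end{example}

\section{Escape for vector fields}\label{sec:fields}

In this section, we show that a vector field either has an escape curve or can be
separated from a family of outward directions. We begin by constructing these
directions, which depend only on a finite set of polynomials.

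\subsection{Power curves}
A \textbf{velocity} at a point $z$ is the derivative at $z$ of a $C^1$ curve,
defined on an open interval, that passes through $z$. We use the convention
$0\log0=0$.

\begin{lemma}\label{lem:power}
Let $P$ be a finite set of nonzero polynomials on $\R^m$. There exist a constant
$C>0$ and a regular map $Y\colon\R^m\rightrightarrows\R^m$ such that, for every
$z\in\R^m$ and $w\in Y(z)$,
\begin{enumerate}[(i)]
\item $w$ is the velocity at $z$ of a curve on which each $p\in P$ has constant
sign; and
\item $\bigl|\,dp_z(w)-p(z)\log|p(z)|\,\bigr|\le C\,|p(z)|$ for each $p\in P$.
\end{enumerate}
Property (ii) also holds for all $w\in\conv Y(z)$.
\end{lemma}
\begin{proof}
Identify $\R^m$ by stereographic projection with the subset $\{e\ne0\}$ of the unit
sphere $\mathbb S^m$, where $e$ is $1$ minus the last coordinate. Each $p\in P$ has
the form $\hat p/e^{\deg p}$, where $\hat p$ is a nonzero polynomial function on
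the sphere.

By Hironaka's theorem \cite{Hir,BM}, there is a surjective analytic map from a
compact real-analytic $m$-manifold to $\mathbb S^m$ under which $e\prod_p\hat p$
pulls back, in suitable coordinates centered at any point, to a monomial times a
nonvanishing analytic function. By unique factorization, each factor of this
product has the same form. Rescaling coordinates and using compactness, we obtain
finitely many maps $\varphi_j\colon[-1,1]^m\to\mathbb S^m$, analytic near the cube,
whose images cover the sphere and for which $e\circ\varphi_j$ and all
$\hat p\circ\varphi_j$ have this form on the whole cube.

For $u$ in the cube and $s>0$, let $u(s)$ be the point with coordinates
$\sgn(u_i)|u_i|^s$. This is a smooth curve in the cube along which each coordinate
has constant sign. Its derivative at $s=1$ is
\[
\theta(u)=(u_1\log|u_1|,\dots,u_m\log|u_m|),
\]
which is continuous in $u$. We define
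\[
Y(z)=\{(d\varphi_j)_u(\theta(u))\mid\varphi_j(u)=z\},\qquad z\in\R^m.
\]
The values of $Y$ are nonempty. The part of its graph over a compact set
$Z\subset\R^m$ is a continuous image of the compact set
$\bigsqcup_j\varphi_j^{-1}(Z)$, so $Y$ is regular. The signs of $e$ and of each
$\hat p$ are constant along $\varphi_j(u(s))$. This proves (i), and also (ii) when
$p(z)=0$.

If $p(z)\ne0$, write $p\circ\varphi_j=a(u)\,u^\alpha$, where
$\alpha\in\mathbb Z^m$ and $a$ is analytic and nonvanishing on the cube. Since
$|u(s)^\alpha|=|u^\alpha|^s$, we have
\[
\frac{d}{ds}\Big|_{s=1}\log\bigl|p(\varphi_j(u(s)))\bigr|
=\log|p(z)|-\log|a(u)|+\frac{da_u(\theta(u))}{a(u)}.
\]
The last two terms are bounded on the cube, which proves (ii). The final
assertion holds because (ii) is a convex condition on $w$.
\end{proof}

\subsection{An alternative}
The map $\xi$ in the next proposition plays the role of the gradient of a Lyapunov
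function, although it need not be a gradient.

\begin{prop}\label{prop:alt}
Let $X$ be a vector field on $A$ whose zeros form a compact set, and suppose that
$X$ has no escape curve. Then for all large $R$ there is a continuous map
$\xi\colon A_R\to\R^N$ such that, at each $x\in A_R$,
\begin{enumerate}[(i)]
\item $\ip{\xi(x)}{X(x)}<0$; and
\item some curve in $A$ has a velocity $w$ at $x$ with $d\rho_x(w)>0$ and
$\ip{\xi(x)}{w}>0$.
\end{enumerate}
\end{prop}
\begin{proof}
We work in $\R^{2N}$, with coordinates $z=(x,v)$ and projection $\pi(x,v)=x$. Fix
finitely many polynomials in $x$ whose signs determine membership in $A$. Let
$\mathcal P$ be the collection of finite sets of nonzero polynomials in $z$ that
contain these polynomials and $\rho$. (We may assume that $A$ is not compact, so
that $\rho\ne0$.) For $P\in\mathcal P$, let $Y_P$ and $C_P$ be given by
Lemma~\ref{lem:power}. Call $x\in A$ \emph{$P$-aligned} if
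\[
\pi(w)=\lambda X(x)\quad\text{for some $\lambda>0$ and }w\in\conv Y_P(x,X(x)).
\]

\emph{Step 1: it suffices to find $P$ whose aligned points form a bounded set.}
Given such a $P$, take $R>e^{C_P}$ so large that $A_R$ contains no aligned point
and no zero of $X$. For $x\in A_R$ and $w\in\conv Y_P(x,X(x))$,
Lemma~\ref{lem:power}(ii) gives
\[
d\rho_x(\pi(w))\ge R(\log R-C_P)>0.
\]
In particular, $\pi(w)\ne0$. It follows that the convex hull of
$\pi(Y_P(x,X(x)))\cup\{-X(x)\}$ does not contain $0$. This hull is a regular
function of $x$, so Lemma~\ref{lem:acute} provides a map $\xi$ acute to it. Then
(i) holds. So does (ii), because the curves in Lemma~\ref{lem:power}(i) project
into $A$.

We now suppose that the $P$-aligned points form an unbounded set for every $P$,
and construct an escape curve.

\emph{Step 2: separating scales.}
Fix $P\in\mathcal P$ and let $r=|P|^2$. Set $\ell_0=2C_P+2$ and
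$\ell_{i+1}=e^{4\ell_i}$. Choose a $P$-aligned point $x_P$ with
$\log\rho(x_P)\ge\ell_{r+1}$, together with witnesses $w_P$ and $\lambda_P$, and
put $z_P=(x_P,X(x_P))$. There are at most $r$ numbers of the form
\[
\bigl|\log|p(z_P)/q(z_P)|\bigr|,\qquad p,q\in P,\quad p(z_P)q(z_P)\ne0.
\]
Hence one of the disjoint intervals $(\ell_i,\ell_{i+1})$, $0\le i\le r$, contains
none of them. Let $L_P$ be its left endpoint.

Choose an ultrafilter on $\mathcal P$ that contains $\{P\mid p\in P\}$ for every
nonzero polynomial $p$, and let $\R^*$ be the corresponding ultrapower of $\R$. The
families above define $z=(x,v)$, $w$, $\lambda$ and $L$ over $\R^*$, with
\[
x\in A,\qquad v=X(x),\qquad \pi(w)=\lambda v,\qquad\lambda>0,\qquad L\ge2.
\]
The functions $\exp$ and $\log$ extend to $\R^*$. Let $K=\R(z)\subset\R^*$ be the
ordered field generated over $\R$ by the coordinates of $z$, and put $t=\rho(x)$.
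By construction, $\log t\ge e^{4L}$, and
\begin{equation}\label{eq:gap}
\bigl|\log|g|\bigr|\le L\quad\text{or}\quad\bigl|\log|g|\bigr|\ge e^{4L}
\qquad\text{for every }g\in K\setminus\{0\}.
\end{equation}

Let $\OO=\{g\in K\mid|g|\le e^L\}$. A sum or product of two elements of $\OO$ has
absolute value at most $e^{2L}$, so it lies in $\OO$ by \eqref{eq:gap}. Thus $\OO$
is a convex subring of $K$. It contains $\mathbb Z$, hence $\R$, and $t>\OO$.
Moreover, $g\prec1$ if and only if $|g|<e^{-L}$.

\emph{Step 3: the derivation.}
For every polynomial $p$, Lemma~\ref{lem:power}(ii) gives
\[
\bigl|\,dp_z(w)-p(z)\log|p(z)|\,\bigr|\le\tfrac12L\,|p(z)|.
\]
In particular, $p(z)=0$ implies $dp_z(w)=0$. Hence $D(p(z))=dp_z(w)$ is well
defined, and it extends by the quotient rule to an $\R$-linear derivation
$D\colon K\to\R^*$ satisfying
\begin{equation}\label{eq:log}
\Bigl|\frac{Dg}{g}-\log|g|\Bigr|\le L\qquad\text{for every }g\in K\setminus\{0\}.
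\end{equation}
It follows that $Dt>0$. Define $g'=Dg/Dt$, so that $t'=1$. Since $Dx=\lambda v$
and $Dt=\lambda\,d\rho_x(v)$, we have
\begin{equation}\label{eq:solves}
d\rho_x(v)>0\qquad\text{and}\qquad x'=\frac{v}{d\rho_x(v)}\in K^N.
\end{equation}

The relative algebraic closure of $\R(x)$ in $\R^*$ is real closed, so it contains
the coordinates of $v=X(x)$ by the Tarski--Seidenberg principle. Differentiating
the minimal polynomial of $v_i$ over $\R(x)$ shows that $v_i'\in K$. Therefore
$g\mapsto g'$ maps $K$ into itself, and $K$ extends $\R(t)$ as an ordered valued
differential field.

\emph{Step 4: $K$ is a pre-$H$-field.}
If $g>\OO$, then $\log g>L$, so $g'>0$ by \eqref{eq:log}. This is (H2). For (H1),
let $f\in\OO$ and $0\ne g\prec1$. By \eqref{eq:log},
\[
|Df|\le|f|\bigl(\bigl|\log|f|\bigr|+L\bigr)\le2Le^L\le e^{2L},
\]
where we use $\bigl|f\log|f|\bigr|\le1$ when $|f|\le1$. By \eqref{eq:gap} and
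\eqref{eq:log},
\[
|Dg/g|\ge e^{4L}-L>e^{3L}.
\]
Hence $|f'|/|g'/g|<e^{-L}$, which says that $f'\prec g'/g$.

By \eqref{eq:solves}, the point $x\in K^N$ solves \eqref{eq:escape} for $X$.
Corollary~\ref{cor:transfer} now gives an escape curve, contrary to hypothesis.
\end{proof}

\section{Escape for inclusions}\label{sec:incl}

Step 3 above used the fact that the velocity is algebraic over the position,
which can fail for an inclusion. We therefore enlarge the inclusion slightly, so
that it contains a vector field, and then remove the error.

\subsection{Approximate selections}

\begin{defn}
Let $F$ be an inclusion on $A$. For $k\ge1$, put
$\varepsilon_k(x)=(1+\rho(x)^2)^{-k}$. The \textbf{$k$th enlargement} of $F$ is
\[
F_k(x)=\conv F\bigl(A\cap B(x,\varepsilon_k(x))\bigr)+B(0,\varepsilon_k(x)).
\]
\end{defn}

The maps $F_k$ decrease with $k$ and contain $F$. Each is locally bounded and has
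convex values, and its graph is semialgebraic and open in $A\times\R^N$. Part (i)
of the next lemma is a semialgebraic form of Cellina's approximate selection
theorem \cite{Cel}.

\begin{lemma}\label{lem:select}
Let $F$ be an inclusion on $A$.
\begin{enumerate}[(i)]
\item For every $k$, there is a vector field $X$ on $A$ with $X(x)\in F_k(x)$ for
all $x$. If $A$ is a semialgebraic manifold and $F$ is tangent to it, then $X$ can
be chosen tangent.
\item If the equilibria of $F$ form a compact set, then for all large $k$ we have
$0\notin F_k(x)$ outside a compact set.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), choose a semialgebraic selection of $F$, and partition $A$ into finitely
many cells $S_j$ on each of which it is continuous. Cells are locally closed, so
the Tietze theorem extends its restriction to $S_j$ to a continuous semialgebraic
map $X_j$ on an open neighborhood of $S_j$ in $A$. In the manifold case, project
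$X_j$ orthogonally to the tangent spaces; this does not change it on $S_j$.

The set $U_j$ of points where $X_j(x)\in F_k(x)$ is open and semialgebraic, and it
contains $S_j$. Put $a_j(x)=\min\{1,\dist(x,A\setminus U_j)\}$. Since $F_k$ is
locally bounded, the restriction of $a_jX_j$ to $U_j$ extends continuously by zero
to $A$. Then $X=\sum_ja_jX_j/\sum_ja_j$ is as required.

For (ii), let $\delta(R)$ be the supremum of those $\delta\in(0,1]$ such that
\[
0\notin\conv F(A\cap B(x,\delta))+B(0,\delta)\qquad\text{for all }x\in A_R.
\]
If there were no such $\delta$, then compactness, regularity and Carath\'eodory's
theorem would give an equilibrium in $A_R$. Hence $\delta(R)$ is a positive
semialgebraic function for large $R$. It eventually exceeds $(1+R^2)^{-k}$ when
$k$ is large.
\end{proof}

\subsection{Removing the error}

\begin{prop}\label{prop:limit}
Let $F$ be an inclusion on $A$ whose equilibria form a compact set. If every $F_k$
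has an escape curve, then so does $F$.
\end{prop}
\begin{proof}
By Carath\'eodory's theorem and the fact that $\hardy$ is real closed, for each $k$
there are vectors $y,e,z_i,v_i\in\hardy^N$ and nonnegative scalars
$a,b,c_i\in\hardy$, where $0\le i\le N$, such that
\begin{equation}\label{eq:witness}
\begin{gathered}
y,z_i\in A,\qquad\rho(y)=t,\qquad v_i\in F(z_i),\\
a+b=1,\qquad\sum_ic_i=1,\qquad ay'=b\Bigl(\sum_ic_iv_i+e\Bigr),
\end{gathered}
\end{equation}
and such that $|z_i-y|$ and $|e|$ are at most $t^{-k}$.

Let $K$ be the ultrapower of $\hardy$ by a nonprincipal ultrafilter on the indices
$k$. It is a pre-$H$-field whose valuation ring $\OO$ is the ultrapower of the ring
of bounded germs. The solutions above define a solution of \eqref{eq:witness} in
$K$, which we denote by the same letters. Consider the convex subring and its
maximal ideal
\[
\mathcal B=\{f\in K\mid|f|\le t^j\text{ for some }j\in\mathbb N\},\quad
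\mathcal I=\{f\in K\mid|f|\le t^{-j}\text{ for all }j\in\mathbb N\}.
\]
We claim that $\overline K=\mathcal B/\mathcal I$ is a pre-$H$-field extending
$\R(t)$.

If $f\in\hardy$ and $|f|\le t^j$ with $j\in\mathbb Z$, then $f/t^j$ is bounded, so
its derivative tends to zero. It follows that $|f'|\le t^j$. This implication
passes to $K$, so the derivation preserves $\mathcal B$ and $\mathcal I$, and
$\overline K$ is an ordered differential field. We have
$\mathcal I\subset\{f\mid f\prec1\}\subset\OO\subset\mathcal B$, and we give
$\overline K$ the valuation ring $\OO/\mathcal I$.

Let $g$ be a unit of $\mathcal B$ with $g\prec1$ or $1/g\prec1$. Then
$g'/g\in\mathcal B$, and (H1) with $f=1/t$ gives $t^{-2}\prec g'/g$. Hence $g'/g$
and $g'$ are units of $\mathcal B$, and they remain nonzero in $\overline K$.
Conditions (H1) and (H2) therefore descend from $K$ to $\overline K$. This proves
the claim.

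Now $|y|$ and the $|v_i|$ are bounded by a power of $t$ that does not depend on
$k$. Indeed, the suprema of $|x|$ on $A_R$ and of $|F|$ on the unit neighborhood
of $A_R$ are finite semialgebraic functions of $R$. Thus all entries of
\eqref{eq:witness} lie in $\mathcal B$, while the coordinates of $e$ and $z_i-y$
lie in $\mathcal I$.

By the finiteness theorem, membership in a closed semialgebraic set is preserved
by reduction modulo $\mathcal I$. Hence $\bar y\in A$, $\rho(\bar y)=t$ and
$\bar v_i\in F(\bar y)$. Convexity of the values of $F$ persists in ordered field
extensions, so
\[
\bar v:=\sum_i\bar c_i\bar v_i\in F(\bar y),\qquad\bar a\,\bar y'=\bar b\,\bar v.
\]
We have $\bar v\ne0$ because $\rho$ is bounded on the equilibria, and
$\bar y'\ne0$ because $\rho(\bar y)'=1$. Since $\bar a+\bar b=1$, both $\bar a$ and
$\bar b$ are positive. Thus $\bar y$ solves \eqref{eq:escape} for $F$, and
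Corollary~\ref{cor:transfer} applies.
\end{proof}

\section{Equilibria}\label{sec:equil}

We can now prove the main theorem and derive its consequences for bounded and
persistent systems.

\subsection{A Poincar\'e--Hopf theorem}

\begin{thm}\label{thm:main}
Let $F$ be an inclusion on an $n$-dimensional semialgebraic manifold $M$, and
suppose that its equilibria form a compact, possibly empty, set. Then at least
one of the following holds.
\begin{enumerate}[(i)]
\item $F$ has an escape curve, and hence a non-oscillating trajectory that tends
to infinity in forward time.
\item For all large $R$, every section of $TM$ over $M_R$ that is acute to $F$ is
homotopic to $-\nu$ through nowhere-zero sections, and
\[
\ind F=(-1)^n\chi(M).
\]
\end{enumerate}
\end{thm}
\begin{proof}
Suppose that (i) fails. By Proposition~\ref{prop:limit}, $F_k$ has no escape curve
when $k$ is large. Choose $k$ so large that Lemma~\ref{lem:select}(ii) also
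applies, and let $X$ be a tangent vector field with values in $F_k$. (If $F$ is
single-valued, simply take $X=F$.) Then $X$ has no escape curve, and its zeros
form a compact set.

For large $R$, let $\xi$ be given by Proposition~\ref{prop:alt}. Orthogonal
projection does not change inner products with tangent vectors, so we may assume
that $\xi$ is tangent to $M$. The sets $\conv(F(x)\cup\{X(x)\})$ omit $0$ on $M_R$,
so there is a section $\zeta$ over $M_R$ acute to both $F$ and $X$.

The linear homotopies between consecutive sections in the list
\[
\zeta,\qquad X,\qquad-\xi,\qquad-\nu
\]
vanish nowhere. For the first two, this follows from $\ip{\zeta}{X}>0$ and
$\ip{X}{-\xi}>0$. For the third, $\xi(x)$ and $\nu(x)$ both have positive inner
product with the vector $w$ of Proposition~\ref{prop:alt}(ii). Since the sections
acute to $F$ form a convex set, all of them are homotopic to $-\nu$.

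By the Poincar\'e--Hopf theorem for manifolds with boundary \cite{Mil}, a field on
$M\cap\{\rho\le R\}$ that points inward along the boundary has total index
$(-1)^n\chi(M\cap\{\rho\le R\})=(-1)^n\chi(M)$.
\end{proof}

\begin{example}
The homotopy statement carries more information than the index formula. Let $X$
be a nowhere-zero vector field on the cylinder $\mathbb S^1\times\R$, so that
$\ind X=0=\chi$. If $X$ has nonzero winding number along
$\mathbb S^1\times\{0\}$ relative to the product framing, then (ii) fails. Hence
some trajectory escapes. \qed
\end{example}

\subsection{Bounded systems}

\begin{cor}\label{cor:cl}
Let $X$ be a polynomial vector field on $\R^n$ with bounded forward trajectories.
Then $X$ has a zero. If it has finitely many zeros, then their indices sum to
$(-1)^n$.

More generally, let $F$ be an inclusion on a semialgebraic manifold $M$ with
$\chi(M)\ne0$. If no trajectory tends to infinity in forward time, then $F$ has an
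equilibrium.
\end{cor}
\begin{proof}
If there are finitely many equilibria, or none, then Theorem~\ref{thm:main}
applies, and its first alternative is excluded. The total index is therefore
$(-1)^n\chi(M)\ne0$, with $\chi(\R^n)=1$. An inclusion without equilibria has total
index zero.
\end{proof}

\begin{example}
The examples of \cite{JY,KR} show that semialgebraicity cannot be dropped. Neither
can convexity of the values. On $\R$, let $F(x)=\{-\sgn x\}$ for $x\ne0$ and
$F(0)=\{-1,1\}$. This regular semialgebraic map has no equilibrium and no escaping
trajectory. \qed
\end{example}

\subsection{Persistent systems}
An open state space can be treated by sending its boundary to infinity. The
following corollary applies, for instance, to mass-action kinetics and to
population models with rational growth rates.

\begin{cor}\label{cor:persist}
Let $X$ be a continuous semialgebraic vector field on $(0,\infty)^n$. Either $X$
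has a zero, or it has a forward trajectory along which each coordinate has a limit
in $[0,\infty]$ and at least one of these limits is $0$ or $\infty$. In
particular, $X$ has a zero if every forward trajectory is bounded and satisfies
$\limsup x_i>0$ for each $i$.
\end{cor}
\begin{proof}
The map $x\mapsto(x,1/(x_1\cdots x_n))$ identifies $(0,\infty)^n$ with a
contractible semialgebraic manifold in $\R^{n+1}$. If $X$ has no zero, then
Theorem~\ref{thm:main} gives an escape curve. Its coordinates lie in $\hardy$, so
they have limits. The first $n$ limits cannot all lie in $(0,\infty)$, since the
curve is unbounded in $\R^{n+1}$.
\end{proof}

\section{Executions of Filippov systems}\label{sec:exec}

In this section, we apply the same two propositions to the beginning of a
trajectory. The difficulty is illustrated by a classical example.

\begin{example}[Filippov \cite{Fil}]
The system
\[
\dot x_1=\sgn x_1-2\sgn x_2,\qquad\dot x_2=2\sgn x_1+\sgn x_2
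\]
has solutions that spiral out of the origin, crossing the axes infinitely often in
every initial time interval. It also has the constant solution, which does not
switch. \qed
\end{example}

The next theorem shows that a solution without initial switching always exists.

\begin{thm}\label{thm:peano}
Let $F$ be an inclusion on $\R^n$, and let $x_0\in\R^n$. There is a trajectory
$x\colon[0,T)\to\R^n$ with $x(0)=x_0$ such that, for every semialgebraic set
$S\subset\R^n$, some initial segment $x((0,\delta))$ is contained in $S$ or is
disjoint from $S$.
\end{thm}
\begin{proof}
We may assume that $x_0=0$. Choose $b\ge2$ such that $|v|\le b-2$ whenever
$|x|\le1$ and $v\in F(x)$. Let $\Delta\subset\R^n$ be the closed ball of radius $b$
about the origin, and put
\[
A=\Delta\times[b,\infty),\qquad\rho(u,s)=s,\qquad
G(u,s)=\{(u-v,s)\mid v\in F(u/s)\}.
\]
Then $G$ is an inclusion on $A$ without equilibria. We claim that it has an escape
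curve. By Lemma~\ref{lem:select}(i) and Proposition~\ref{prop:limit}, it suffices
to find one for each vector field $X=(X^u,X^s)$ with values in some $G_k$. Since
$\varepsilon_k\le\frac12$ on $A$, we have $X^s\ge s-1>0$ and $|X^u-u|\le b-1$. In
particular, $\ip{u}{X^u}>0$ when $|u|=b$.

Suppose that $X$ has no escape curve. Proposition~\ref{prop:alt} gives a map
$\xi=(\xi^u,\xi^s)$ on $\Delta\times\{R\}$ and, at each point, a velocity
$w=(w^u,w^s)$ with $w^s>0$, such that $\ip{\xi}{X}<0<\ip{\xi}{w}$. Dividing these
inequalities by $X^s$ and $w^s$ and subtracting, we get
\begin{equation}\label{eq:brouwer}
\Bigl\langle\xi^u,\frac{w^u}{w^s}-\frac{X^u}{X^s}\Bigr\rangle>0.
\end{equation}
Thus $\xi^u$ vanishes nowhere. By Brouwer's theorem, $u=b\,\xi^u/|\xi^u|$ at some
point of $\Delta$, which necessarily has $|u|=b$. There $\ip{u}{w^u}=0$, because
$|u|$ attains its maximum at an interior parameter of the curve defining $w$. Now
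\eqref{eq:brouwer} gives $\ip{u}{X^u}<0$, a contradiction. This proves the claim.

An escape curve for $G$ has the form $(u(t),t)$, where $|u|\le b$ and
$u-tu'\in F(u/t)$. Set $x(0)=0$ and $x(\tau)=\tau\,u(1/\tau)$ for small $\tau>0$.
With $t=1/\tau$, we have $\dot x=u-tu'\in F(x)$. This derivative is bounded and $x$
is continuous at $0$, so $x$ is a trajectory. The coordinates of $u/t$ lie in
$\hardy$, which gives the assertion about $S$.
\end{proof}

Given a partition of $\R^n$ into finitely many semialgebraic modes, a
\textbf{switching time} of a trajectory is a time at which its mode is not locally
constant.

\begin{cor}
Let $F$ be an inclusion on $\R^n$. Every point is the initial state of a
trajectory that is unbounded or defined for all positive time, and whose switching
times form a well-ordered set for every finite semialgebraic partition.
\end{cor}
\begin{proof}
Consider the trajectories from the given point that have the property in
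Theorem~\ref{thm:peano} immediately after each time in their domain. The
trajectory constructed there is one of them if we interpret this requirement for
a single fixed partition; we now arrange it for all partitions at once.

Choose the germ $u$ in the preceding proof to be real analytic. This is possible
because Theorem~\ref{thm:adh}(iii) holds with a Hardy field of analytic germs
\cite{ADH2}. The resulting trajectory is analytic for small positive times. At
each such time, every polynomial evaluated along it has constant sign immediately
afterward. Thus the collection under consideration is nonempty, for every initial
state.

By Zorn's lemma, the collection has a maximal element $x\colon[0,T)\to\R^n$ under
extension. If $T<\infty$ and $x$ is bounded, then $x$ is Lipschitz and has a limit
at $T$. We could then continue it from that limit, contradicting maximality.
Finally, a strictly decreasing sequence of switching times would converge to a
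time immediately after which the mode is not constant, which is impossible.
\end{proof}

In the language of hybrid systems, one may have to continue past ordinary Zeno
times, but time-reversed Zeno behavior can always be avoided.

\section{Further Directions}
The most immediate question concerns discrete time. Must a continuous
semialgebraic self-map of $\R^n$ with bounded orbits have a fixed point? Our proof
does not settle this, since the transfer in Corollary~\ref{cor:transfer} applies
to differential equations. A discrete analogue would also be the first step toward
hybrid systems with resets.

We would also like to allow vector fields definable in other o-minimal structures,
and in particular rates involving the exponential function. This would require
substitutes for both Lemma~\ref{lem:power} and Theorem~\ref{thm:adh}.

Finally, the ultrapower in Proposition~\ref{prop:alt} shows that finitely many
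test polynomials witness the absence of an escape curve, but it does not bound
their degrees. Explicit bounds could turn the separating map $\xi$ into a
computable certificate.

\end{document}
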